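\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Taut}{Taut}
\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\PP{\mathbb{P}}
\def\AA{\mathbb{A}}\def\Gm{\mathbb{G}_m}
\def\frg{\mathfrak{g}}\def\frh{\mathfrak{h}}\def\frm{\mathfrak{m}}
\def\frz{\mathfrak{z}}\def\fru{\mathfrak{u}}
\def\calA{\mathcal{A}}\def\calB{\mathcal{B}}\def\calD{\mathcal{D}}
\def\calH{\mathcal{H}}\def\calN{\mathcal{N}}\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}\def\calR{\mathcal{R}}\def\calV{\mathcal{V}}
\def\calY{\mathcal{Y}}\def\tY{\widetilde{\mathcal{Y}}}
\def\git{/\!\!/}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
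\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\theoremstyle{definition}
\newtheorem{cons}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title[Pure cohomology of character varieties]{Pure cohomology of character varieties:\\ reductive groups in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M35, 14H60; Secondary 14C30, 17B08}

\begin{document}

\begin{abstract}
We prove two results on the pure cohomology of generic character varieties of a punctured curve, for an arbitrary semisimple group. The first (the Surjectivity Theorem) says that in every genus the cohomology ring of the additive character variety is a quotient of the pure cohomology ring. This is the surjectivity half of Hausel's purity conjecture, for all groups. The second attaches independent pure classes to the \'etale covers of the curve whose Galois group is the component group of a rigid nilpotent element. For groups such as $F_4$ and $E_8$, the pure cohomology therefore grows exponentially with the genus. Both results are obtained by constructing algebraic cycles on the moduli space of connections, and testing their weights on the character variety by specialization.
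\end{abstract}

\maketitle

\section{Introduction}

We fix a connected semisimple group $G$ over $\CC$, with maximal torus $T$, Weyl group $W$ and Killing form $\langle\,,\rangle$. We also fix a smooth connected projective curve $X$ of genus $g$ with distinct points $x_0,x_1,\dots,x_k$, where $k\geq1$. The point $x_0$ is a base point and the others are punctures. For $1\leq i\leq k$, let $P_i$ be a parabolic subgroup with Levi factor $L_i\supset T$. Put $\mathbf{Z}=\prod_iZ(L_i)^\circ$, with Lie algebra $\frz$. For $t\in\mathbf{Z}$ and $\xi\in\frz$, consider
\begin{align*}
R(t)&=\Big\{(A_j,B_j,h_i)\in G^{2g}\times\prod_iG/L_i\ \Big|\ \prod_j[A_j,B_j]\prod_ih_it_ih_i^{-1}=1\Big\};\\
A(\xi)&=\Big\{(a_j,b_j,h_i)\in\frg^{2g}\times\prod_iG/L_i\ \Big|\ \sum_j[a_j,b_j]+\sum_i\Ad(h_i)\xi_i=0\Big\}.
\end{align*}
The quotients $M(t)=R(t)\git G$ and $Q(\xi)=A(\xi)\git G$ are the \emph{character variety} and the \emph{additive character variety}.

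We call $\xi$ \emph{generic} if $Z_G(\xi_i)=L_i$ for all $i$, and if for every proper Levi subalgebra $\frm\supset\mathrm{Lie}\,T$ and all $w_i\in W$, the element $\sum_iw_i\xi_i$ is not orthogonal to the center $\frz(\frm)$. We assume that the open set $\Xi\subset\frz$ of generic elements is nonempty. This is automatic if $L_1=T$.

Cohomology has coefficients in $\QQ$. The \emph{pure cohomology} of a smooth variety, or of one with quotient singularities, is the subring $PH^*=\bigoplus_dW_dH^d$.

For $\mathrm{GL}_n$, Hausel's purity conjecture predicts that $PH^*(M(t))$ agrees with $H^*(Q(\xi))$; see \cite[Sec. 1.3]{HLRV}. In that case $Q(\xi)$ is a quiver variety, and McGerty and Nevins \cite{MN1,MN2} proved that both rings are generated by tautological classes. The numerical version of the conjecture for twisted $\mathrm{GL}_n$-character varieties, formulated in \cite[Sec. 4.4]{HRV}, was recently proved by Schiffmann and Vasserot \cite{SV}.

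For general groups, Giannini, Kamgarpour, Nam and Whitbread \cite{GKNW} counted the points of both varieties when all $L_i=T$, and Su \cite{Su} proved the $P=W$ conjecture. In genus zero, $Q(\xi)$ is an open subset of the moduli space of connections. The authors of \cite{GKNW} point out that this direct relation between the two varieties is lost in higher genus, and they raise the problem of finding the analogues of the conjectures of \cite{HLRV} for reductive groups. This paper is about the pure part of that problem, in every genus. No quiver description is available here, and we use no form of Kirwan surjectivity.

\subsection{Main results}

\subsubsection{The Surjectivity Theorem}
An \emph{arc in the direction $\xi\in\Xi$} is an algebraic map $s\mapsto t(s)\in\mathbf{Z}$, defined on a Zariski neighborhood $C$ of $0\in\AA^1$, such that
\begin{equation*}
t(s)=\exp(s^2\xi(s))
\end{equation*}
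near $0$, with $\xi(s)$ holomorphic and $\xi(0)=\xi$. In Sec. \ref{ss:spec} we degenerate $R(t(s))$ to $A(\xi)$. For small $s\neq0$ this gives a homomorphism of graded rings
\begin{equation*}
\nu:H^*(M(t(s)))\to H^*(Q(\xi)).
\end{equation*}
When $g=0$, it is the pull-back along the Riemann--Hilbert map.

\begin{tha}[the Surjectivity Theorem, see Sec. \ref{ss:pfA}]
For every $G$, every genus, every arc in a generic direction $\xi$ and all small $s\neq0$, the homomorphism
\begin{equation*}
\nu:PH^*(M(t(s)))\to H^*(Q(\xi))
\end{equation*}
is surjective. In particular, for $t$ in a dense Zariski open subset of $\mathbf{Z}$ and all $d$,
\begin{equation}\label{eq:ineq}
\dim PH^d(M(t))\geq\dim H^d(Q(\xi)).
\end{equation}
\end{tha}

One cannot ask for an isomorphism in this generality. For example, $M(t)$ may be disconnected for an adjoint group, while $Q(\xi)$ is connected \cite{GKNW}. Our second result shows that in higher genus the kernel can be very large, even if $G$ is both adjoint and simply connected.

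\subsubsection{Pure classes from covers of the curve}
Recall that a nilpotent element $e\in\frg$ is \emph{rigid} if its orbit $\calO$ is the only sheet containing it. Equivalently, every element close to $e$ whose orbit has dimension $\dim\calO$ lies in $\calO$. Let $\Gamma_e=\pi_0(Z_G(e))$. Put $\calP=\prod_iG/P_i$, and let $\calP^e\subset\calP$ be the zero locus of the vector field defined by $e$. We write $\pi=\pi_1(X,x_0)$.

\begin{thb}[See Sec. \ref{ss:pfB}]
Assume that $L_1=T$ and $2g-2>\rk G$. Let $e\neq0$ be a rigid nilpotent element, and put
\begin{equation*}
r=(g-1)\dim\calO+\codim_{\calP}\calP^e.
\end{equation*}
Let $n_g(e)$ be the number of conjugacy classes of homomorphisms $\pi\to\Gamma_e$ that lift to a homomorphism $\pi\to Z_G(e)$ with finite image. Then, for $t$ in a dense Zariski open subset of $\mathbf{Z}$,
\begin{equation*}
\dim PH^{2r}(M(t))\geq n_g(e)\geq c\,|\Gamma_e|^{2g},
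\end{equation*}
where $c>0$ depends only on $G$ and $e$.
\end{thb}

The orbit $\widetilde{A}_1$ in $F_4$ is rigid with $\Gamma_e=S_2$, and the orbit $D_4(a_1)+A_1$ in $E_8$ is rigid with $\Gamma_e=S_3$ (see \cite{CM,dGE}). On the other hand, the total Betti number of $Q(\xi)$ grows only polynomially in $g$ (Rem. \ref{rm:poly}).

Both theorems are lower bounds. We do not determine the kernel of $\nu$, and hence we do not obtain a formula for the whole pure cohomology.

\subsection{An application}
Let $D=\dim M(t)$. By \cite[Th. A and Cor. B]{Su}, for general $t$ the subspace $W_{2j}H^*(M(t))$ is the $j$-th step of the perverse filtration of the parabolic Hitchin map. The relative hard Lefschetz theorem then gives $\dim PH^{2j}=\dim\Gr^W_{2D-2j}H^D$. Hence \eqref{eq:ineq} implies
\begin{equation*}
\dim\Gr^W_{2D-2j}H^D(M(t))\geq\dim H^{2j}(Q(\xi)),
\end{equation*}
and Th. B gives an exponential lower bound for the middle Betti number of $M(t)$.

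\subsection{Organization of the paper and remarks on the proofs}
In Sec. \ref{s:local}, we specialize the cohomology of $M(t(s))$ to a local model at each local system with finite monodromy. These models are parabolic versions of the quadratic cones of Goldman and Millson \cite{Go,GM}; a comparison with a local model is also part of the method of \cite{SV}. The useful point is Lem. \ref{l:strict}: if a pure class of a local model lifts to $M(t(s))$ at all, then it lifts to a pure class. We are therefore free to construct lifts by transcendental means.

In Sec. \ref{s:cayley}, we generate $H^*(Q(\xi))$ by tautological classes and by classes that come from nilpotent stabilizers. The tool is the Cayley trick. It plays the role of the dimensional reduction of Kontsevich--Soibelman and Davison \cite{KS,Da}, and of the Fourier transform in the point counts of \cite{HLRV,GKNW}.

In Sec. \ref{s:dR}, we realize the same degenerations on the moduli space of connections. This space, unlike the character variety, is cut out by equations that are affine linear over the moduli of bundles, so the Cayley trick applies to it as well. The input is Atiyah's observation \cite{At} that nilpotent endomorphisms do not obstruct connections.

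In Sec. \ref{s:proofs}, we prove Th. A and Th. B, using the loci of bundles that carry a nilpotent infinitesimal automorphism.

\section{Local models and specialization}\label{s:local}

In this section we construct the map $\nu$ and its analogues at other local systems, and we study their behavior with respect to weights.

\subsection{Conventions on weights}
Equivariant cohomology and Borel--Moore homology are computed on algebraic approximations of the Borel construction, so they carry mixed Hodge structures \cite{De}. If $G$ acts on an affine variety with finite stabilizers, we identify the equivariant cohomology with the cohomology of the quotient.

For a variety $Z$ with an action of a linear algebraic group $K$, put
\begin{equation*}
WH^K(Z)=\bigoplus_dW_{-d}H_d^{BM,K}(Z).
\end{equation*}
If $Z$ is smooth, this is $PH_K^*(Z)$ up to regrading. Since $H_d^{BM}$ has weights $\geq-d$, each closed $K$-stable subset $Z'\subset Z$ gives an exact sequence
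\begin{equation}\label{eq:rex}
WH^K(Z')\to WH^K(Z)\to WH^K(Z-Z')\to0.
\end{equation}
In particular, pure classes extend from open subsets.

Let $a$ be an invariant section of an equivariant line bundle on $Z$, with zero locus $Z_0$. It gives a Gysin map $a^!:H^{BM,K}_d(Z)\to H^{BM,K}_{d-2}(Z_0)$. This map preserves $WH^K$, and it commutes with proper push-forward and smooth pull-back. Applying \eqref{eq:rex} to $Z$ and $Z_0$, we get the following statement by induction.

\begin{lemma}\label{l:strata}
Suppose $Z$ has a finite filtration by closed $K$-stable subsets. If $a^!$ is surjective on $WH^K$ for each successive difference, then $a^!:WH^K(Z)\to WH^K(Z_0)$ is surjective.
\end{lemma}

By averaging, it is enough to check such a surjectivity for a subgroup of finite index in $K$.

\subsection{The local models}
Let $\rho:\pi\to G$ be a homomorphism with finite image, viewed as a point of $G^{2g}$. Let $H=Z_G(\rho)$, and write $\frg=\frh\oplus\frh^\perp$ and $e=e^{\frh}+e^\perp$. We recall two facts from \cite{Go}.
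\begin{itemize}
\item The differential $\delta:\frg^{2g}\to\frg$ of $\prod_j[A_j,B_j]$ at $\rho$ has image $\frh^\perp$, and its kernel is the space of cocycles $Z^1(\pi,\frg)$.
\item On this kernel, the $\frh$-component $q$ of the second order term is given by the cup product. It factors through the symplectic vector space $H^1(\pi,\frg)$, where it is the quadratic moment map of $H$.
\end{itemize}
The \emph{local model} at $\rho$ is
\begin{equation*}
A_\rho(\xi)=\Big\{(u,h_i)\in Z^1(\pi,\frg)\times\prod_iG/L_i\ \Big|\ q(u)+\sum_i(\Ad(h_i)\xi_i)^{\frh}=0\Big\}.
\end{equation*}
For $\rho=1$ we have $H=G$ and $A_\rho(\xi)=A(\xi)$.

We call $\xi\in\Xi$ \emph{very generic} if $\langle\sum_iw_i\xi_i,\lambda\rangle\neq0$ for all $w_i\in W$ and all nonzero cocharacters $\lambda$ of $T$. Such $\xi$ exist if $L_1=T$. \emph{From now on, we assume that $\xi$ is generic, and that it is very generic whenever $\rho\neq1$.}

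\begin{lemma}\label{l:subm}
The $\frh$-valued map defining $A_\rho(\xi)$ is a submersion along $A_\rho(\xi)$. The group $G$ acts on $A(\xi)$ with finite stabilizers.
\end{lemma}
\begin{proof}
The map factors through the moment map of $H$ on the affine variety $H^1(\pi,\frg)\times\prod_iG/L_i$. It suffices to show that the stabilizers on the zero fiber of this moment map are finite. If one of them is not, then a point in a closed orbit is fixed by a nontrivial cocharacter $\lambda$ of $H$. Pairing the equation with $\lambda$, and conjugating $\lambda$ into $T$, gives $\langle\sum_iw_i\xi_i,\lambda\rangle=0$ for some $w_i$. This is impossible for very generic $\xi$.

If $\rho=1$, all entries of the fixed point lie in the centralizer $\frm$ of $\lambda$. We may then pair the equation with all of $\frz(\frm)$, and this contradicts genericity.
\end{proof}

The same argument shows that $R(t(s))$ is smooth with finite stabilizers for small $s\neq0$; see also \cite[Sec. 3]{GKNW}. The next proposition is the complex version of a conjecture in \cite{GKNW}. Its proof is an adaptation of the argument of Crawley-Boevey and Van den Bergh \cite{CBV}.

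\begin{prop}\label{p:pure}
We have $H^*(Q(\xi))=PH^*(Q(\xi))$.
\end{prop}
\begin{proof}
Let $Z$ be the variety of tuples $(s,a_j,b_j,P_i',z_i)$ with $s\in\AA^1$, $a_j,b_j\in\frg$ and $P_i'\in G/P_i$, where $z_i$ lies in the coset of the nilradical of $\mathrm{Lie}\,P_i'$ defined by $s^2\xi_i$, and $\sum_j[a_j,b_j]+\sum_iz_i=0$. It is projective over an affine variety. Linearize the $G$-action by an ample line bundle on $\calP$ whose weight $\theta\in\frz$ is generic. This is possible because the ample weights are Zariski dense in $\frz$.

A point fixed by a nontrivial cocharacter is fixed by the connected center of the corresponding Levi subgroup. Since $\theta$ is generic, this torus acts nontrivially on the fiber of the line bundle, so the point is unstable. Hence all semistable points are stable. In particular $Z^{ss}$ is smooth over $\AA^1$, because it is defined by a moment map equation. Over $s\neq0$, Lem. \ref{l:subm} shows that no nontrivial cocharacter has a limit. All these points are therefore stable by the Hilbert--Mumford criterion.

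Let $\overline{Z}=Z^{ss}\git G$, and let $\overline{Z}_0$ be its fiber over $0$. Let $\Gm$ act with weight $1$ on $s,a_j,b_j$ and with weight $2$ on the $z_i$. This action contracts both $\overline{Z}$ and $\overline{Z}_0$ to a projective variety. Both have quotient singularities, so both have pure cohomology. By the Gysin sequence, $H^{d+1}(\overline{Z}-\overline{Z}_0)$ has weights $\leq d+2$. But $\overline{Z}-\overline{Z}_0\cong Q(\xi)\times\Gm$, so this group contains $H^d(Q(\xi))(-1)$.
\end{proof}

\subsection{The specialization maps}\label{ss:spec}
For a point $y$ of a smooth variety $Y$, let $\Def_yY\to\AA^1$ be the deformation to the normal cone. It is smooth, it equals $Y\times\Gm$ over $s\neq0$, and its fiber over $0$ is $T_yY$.

\begin{cons}\label{cons:betti}
Choose a $G$-equivariant morphism $\kappa:G\to\frg$ with $\kappa(1)=0$ and $d_1\kappa=\mathrm{id}$. For instance, project $c-1$ equivariantly to $\frg$ in a faithful representation. Fix an arc $t(s)$ in the direction $\xi$. On $(\Def_\rho G^{2g})|_C\times\prod_iG/L_i$, consider
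\begin{equation*}
m=\prod_j[A_j,B_j]\prod_ih_it_i(s)h_i^{-1};\qquad
\sigma_B=s^{-2}\kappa(m)^{\frh}+s^{-1}\kappa(m)^\perp.
\end{equation*}
Since $\delta$ has image $\frh^\perp$, the map $\sigma_B$ is regular along $s=0$. There, its $\frh^\perp$-component is $\delta$, and on $\ker\delta$ its $\frh$-component is the map defining $A_\rho(\xi)$.

Let $\calB$ be the open part of $\sigma_B^{-1}(0)$ where $m=1$ and $\sigma_B$ is a submersion relative to $C$. By Lem. \ref{l:subm}, this is a smooth $H$-equivariant family over $C$ with $\calB_0=A_\rho(\xi)$. Its other fibers are open in $R(t(s))$.

In a smooth family, any compact subset of the special fiber can be pushed into the nearby fibers, uniquely up to homotopy. We apply this to an approximation of the Borel construction, and to a compact deformation retract of its special fiber. For small $s\neq0$, we get a homomorphism of graded rings
\begin{equation*}
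\nu_\rho:H^*(M(t(s)))=H_G^*(R(t(s)))\to H_H^*(\calB_s)\to H_H^*(A_\rho(\xi)).
\end{equation*}
The map $\nu$ of the Introduction is $\nu_1$.
\end{cons}

\begin{lemma}\label{l:strict}
Let $\rho_1,\dots,\rho_n$ be homomorphisms as above. Let $x\in H^d(M(t(s)))$ be a class such that every $\nu_{\rho_l}(x)$ is pure. Then there is $x'\in PH^d(M(t(s)))$ with $\nu_{\rho_l}(x')=\nu_{\rho_l}(x)$ for all $l$.
\end{lemma}
\begin{proof}
The groups $H^d(M(t(s)))$ form an admissible variation of mixed Hodge structure on a punctured neighborhood of $0$, with weight filtration $W$. Let $N$ be the logarithm of the unipotent part of the monodromy. The limit mixed Hodge structure has weight filtration $W'$, the monodromy filtration of $N$ relative to $W$ (see \cite{SZ,Sa}).

The last arrow in the definition of $\nu_\rho$ is the base change map from the nearby cycles of the direct image to the cohomology of the nearby cycles on $\calB_0$. The latter sheaf is constant, since $\calB$ is smooth over $C$. By \cite{Sa}, the map $\bigoplus_l\nu_{\rho_l}$ is thus a morphism of mixed Hodge structures for $W'$, and it kills the image of $N$. By strictness we may assume that $x\in W'_d$.

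It remains to show that $W'_d\subset W_d+\mathrm{Im}\,N$. Suppose $x\in W'_d\cap W_j$ with $j>d$. On $\Gr^W_j$, the filtration $W'$ is the monodromy filtration centered at $j$, so that $W'_d\Gr^W_j=N(W'_{d+2}\Gr^W_j)$. Hence we can move $x$ into $W'_d\cap W_{j-1}$ by subtracting an element of $\mathrm{Im}\,N$. We conclude by descending induction on $j$.
\end{proof}

\section{Classes from infinitesimal stabilizers}\label{s:cayley}

In this section we describe a general way to produce cohomology classes on the zero locus of a map to $\frg$. We then apply it to the additive character variety. We write $\PP$ for the space of lines in $\frg$, and $n=\dim\frg$.

\subsection{The Cayley trick}\label{ss:cayley}
Let $K\subset G$ be a closed subgroup. Let $\calV\to\calY$ be a smooth morphism of smooth $K$-varieties. Let $\sigma:\calV\to\frg$ be an equivariant morphism that is a submersion along $A=\sigma^{-1}(0)$.

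\begin{cons}\label{cons:Phi}
Consider the hypersurface
\begin{equation*}
\calH=\{(v,[e])\in\calV\times\PP\mid\langle\sigma(v),e\rangle=0\}.
\end{equation*}
It is smooth: one varies $e$ at the points where $\sigma(v)\neq0$, and $v$ at the other points. It contains $A\times\PP$. Restricting to $A\times\PP$ and integrating over $\PP$ defines
\begin{equation*}
\Theta:PH_K^*(\calH)\to PH_K^{*-2(n-1)}(A).
\end{equation*}
We call a closed $K$-stable subset $S\subset\calY\times\PP$ \emph{null} if $\calV\times_{\calY}S\subset\calH$. For such $S$, we define $\Phi$ to be the composition
\begin{equation*}
\Phi:WH^K(S)\to WH^K(\calV\times_{\calY}S)\to WH^K(\calH)=PH_K^*(\calH)\xrightarrow{\Theta}PH_K^*(A).
\end{equation*}
It sends a cycle of codimension $c$ in $\calY\times\PP$ to a class of degree $2(c-n)$.
\end{cons}

Suppose all these data vary in a smooth family, and $\sigma$ is a submersion along $A$ in each fiber. Then $\calH$ is smooth over the base. Hence $\Phi$ intertwines the Gysin map to a fiber with the restriction to that fiber.

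\subsection{The affine case}
Now assume that $\calV\to\calY$ is an affine bundle and that $\sigma$ is affine linear on its fibers. Let $I\subset\calY\times\PP$ be the locus of $(y,[e])$ such that $\langle\sigma,e\rangle$ is constant on $\calV_y$. These constants form a section $a$ of $\calO_{\PP}(1)$ on $I$. Its zero locus $I_0$ is the largest null subset. Let $\Taut$ be the image of $PH_K^*(\calY)$ in $PH_K^*(A)$.

\begin{lemma}\label{l:cayley}
\begin{enumerate}
\item[]
\item $PH_K^*(A)=\Taut+\Phi(WH^K(I_0))$.
\item $\Phi(a^!WH^K(I))\subset\Taut$.
\item If $z\in WH^K(I_0)$ and $\Phi(z)=0$, then $z\in a^!H_*^{BM,K}(I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a class on $\calH$ \emph{ambient} if it is pulled back from $PH_K^*(\calY\times\PP)=PH^*_K(\calV\times\PP)$. Clearly $\Theta$ sends ambient classes to $\Taut$. For $c\in WH^K(I)$, the image of $a^!c$ in $PH_K^*(\calH)$ is the pull-back of the image of $c$ in $PH^*_K(\calY\times\PP)$. This proves (2).

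The subvariety $i:A\times\PP\hookrightarrow\calH$ is the transversal zero locus of $\sigma$, viewed as a section of $\Omega^1_{\PP}(1)$. The top Chern number of this bundle is $\pm1$. Therefore
\begin{equation}\label{eq:Theta}
\Theta(i_*x)=\pm x\qquad\text{for }x\in PH_K^*(A),
\end{equation}
and $\Theta$ is surjective. Next, the open subset $\calH^\circ=\calH-\calV\times_{\calY}I_0$ is an affine bundle over $\calY\times\PP-I$. By \eqref{eq:rex}, every pure class on $\calH$ agrees with an ambient class on $\calH^\circ$, and the difference comes from $WH^K(I_0)$. This proves (1).

For (3), we first show that $\ker\Theta$ consists of ambient classes. The complement of $A\times\PP$ in $\calH$ is a projective bundle over $\calV-A$. Hence every pure class on $\calH$ is the sum of an ambient class and of classes $i_*(x_j\eta^j)$, where $\eta=c_1(\calO_{\PP}(1))$ and $x_j\in PH^*_K(A)$. For $j\geq1$, such a class is ambient: it is the restriction of the push-forward of $x_j\eta^{j-1}$ to $\calV\times\PP$. If the sum lies in $\ker\Theta$, then $x_0\in\Taut$ by \eqref{eq:Theta}. In that case $i_*x_0$ is the product of a class from $\calY$ with $c_{n-1}(\Omega^1_{\PP}(1))$, so it is ambient too.

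Now compare the long exact sequences of the pairs $(\calY\times\PP,\calY\times\PP-I)$ and $(\calH,\calH^\circ)$. The pull-back is an isomorphism on the cohomology of the open subsets, and it is $a^!$ on the relative terms. We get an exact sequence
\begin{equation*}
H_*^{BM,K}(I)\to H_*^{BM,K}(I_0)\oplus H_K^*(\calY\times\PP)\to H_K^*(\calH).
\end{equation*}
If $\Phi(z)=0$, the image of $z$ in the last term is ambient, and (3) follows.
\end{proof}

\subsection{Generators in the additive case}\label{ss:gen}
Take $K=G$ and $\calV=\frg^{2g}\times\prod_iG/L_i$, and let $\sigma$ be the map defining $A(\xi)$. Let $\calY=\frg^g\times\calP$, where $\frg^{2g}\to\frg^g$ is induced by the quotient of $\CC^{2g}$ by any Lagrangian subspace. The choice does not matter, since $\sigma$ is invariant under $\mathrm{Sp}_{2g}$.

Then $\calV$ is a twisted cotangent bundle of $\calY$ and $\sigma$ is its moment map. So $I$ consists of the pairs $(y,[e])$ such that $e$ \emph{fixes} $y$, that is, the vector field of $e$ vanishes at $y$. For such a pair, $e$ lies in the parabolic subalgebras given by $y$, and
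\begin{equation}\label{eq:a}
a(y,e)=\sum_i\langle\Ad(h_i)\xi_i,e\rangle
\end{equation}
for any $h_i$ lying over $y$. Each summand is a character of a parabolic subalgebra, so it only depends on the semisimple part of $e$. In particular, the locus $\calN\subset I$ where $e$ is nilpotent is contained in $I_0$.

\begin{prop}\label{p:gen}
We have $H^*(Q(\xi))=\Taut+\Phi(WH^G(\calN))$.
\end{prop}
\begin{proof}
By Prop. \ref{p:pure} and Lem. \ref{l:cayley}, it suffices to show that $WH^G(I_0)$ is spanned by the images of $WH^G(I)$ and $WH^G(\calN)$. By \eqref{eq:rex}, this amounts to the surjectivity of
\begin{equation*}
a^!:WH^G(I-\calN)\to WH^G(I_0-\calN).
\end{equation*}

We stratify $I-\calN$ by the conjugacy class of the centralizer $M\neq G$ of the semisimple part of $e$. An element of $\frz(\frm)$ with centralizer $M$ has the same fixed points on $\calY$ as the torus $Z(M)^\circ$. Thus the stratum of $M$ is
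\begin{equation*}
G\times^{N_G(M)}(\frz(\frm)^{\mathrm{reg}}\times J)/\Gm,
\end{equation*}
where $J$ is the variety of pairs $(e',y)$ with $e'\in\frm$ nilpotent and $y\in\calY^{Z(M)^\circ}$ fixed by $e'$. By Lem. \ref{l:strata}, it suffices to treat $\frz(\frm)^{\mathrm{reg}}\times J$ with its action of $M\times\Gm$. We may also restrict to one connected component of $\calY^{Z(M)^\circ}$.

On such a component, \eqref{eq:a} shows that $a$ is the linear form $\langle\sum_iw_i\xi_i,-\rangle$ on $\frz(\frm)$, for some $w_i\in W$. It is nonzero because $\xi$ is generic. Hence $a^!$ is an isomorphism from the homology of $\frz(\frm)\times J$ to that of $\ker(a)\times J$. By \eqref{eq:rex}, it remains surjective on $WH^{M\times\Gm}$ after restricting to the regular locus.
\end{proof}

\begin{remark}\label{rm:poly}
The strata of $\calN$ given by the nilpotent orbits are vector bundles, of rank linear in $g$, over varieties that do not depend on $g$. Since $\dim Q(\xi)$ is also linear in $g$, Prop. \ref{p:gen} shows that $\dim H^*(Q(\xi))$ is bounded by a polynomial in $g$.
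\end{remark}

\section{Degenerating the moduli space of connections}\label{s:dR}

In this section we give a second description of $\nu_\rho$, to which the constructions of Sec. \ref{s:cayley} apply.

\subsection{Framed bundles}
Let $\calR$ be the moduli scheme of semistable $G$-bundles $E$ on $X$ with a trivialization at $x_0$ (see \cite[Sec. 9]{Si}). The group $G$ acts on it by changing the trivialization. Since $\ad E$ is semistable of degree $0$, we have
\begin{equation}\label{eq:van}
H^0(X,\ad E(-x_0))=0;\qquad H^1(X,\ad E\otimes\omega_X(x_0))=0.
\end{equation}
The scheme $\calR$ is smooth, with tangent spaces $H^1(X,\ad E(-x_0))$.

From now on, $\calY\to\calR$ denotes the bundle with fibers $\prod_{i\geq1}E_{x_i}/P_i$. An element $e\in\frg$ fixes $E\in\calR$ if and only if it is the value at $x_0$ of a section $\hat e$ of $\ad E$, which is then unique. It fixes a point $y\in\calY$ over $E$ if moreover each $\hat e(x_i)$ lies in the parabolic subalgebra given by $y$. Let $\fru_i$ be the nilradical of this subalgebra. By Serre duality, $T_y^*\calY$ is the space of $\ad E$-valued one-forms with simple poles at $x_0,\dots,x_k$ and with residue in $\fru_i$ at $x_i$ for $i\geq1$. The moment map of $T^*\calY$ is the residue at $x_0$.

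Let $\calD\to\calR$ be the space of connections with simple poles at $x_0,\dots,x_k$. By \eqref{eq:van}, it is an affine bundle, and the residues at $x_1,\dots,x_k$ can be prescribed arbitrarily. We write $r_i$ for $-2\pi\sqrt{-1}$ times the residue at $x_i$. A homomorphism $\rho$ with finite image defines a point $o\in\calR$ and a point $\nabla_\rho\in\calD$, both fixed by $H$.

\begin{lemma}\label{l:nilp}
Let $e\in\frg$ be nilpotent, with orbit $\calO$.
\begin{enumerate}
\item If $e$ fixes $E\in\calR$, then $\hat e$ takes values in $\calO$ at all points of $X$.
\item If $e$ fixes $E$, then $\sum_{i=0}^k\langle r_i,\hat e(x_i)\rangle=0$ for every connection in $\calD_E$.
\item If $e\in\frh$, then the fixed locus $\calR^e$ is smooth at $o$. Its tangent space is $(T_o\calR)^e$, of dimension $g\dim Z_G(e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The invariant polynomials of $\hat e$ are constant, so $\hat e$ is everywhere nilpotent. The endomorphism $\ad\hat e$ of the semistable bundle $\ad E$ has constant rank. Each nilpotent orbit is open and closed in the union of the nilpotent orbits of its dimension, and the claim follows.

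(2) The Jacobson--Morozov parabolic of $\hat e$ at the generic point extends to a parabolic reduction of $E$, whose nilradical contains $\hat e$. This reduction has a connection with simple poles on a large enough finite set, and the residues of that connection are orthogonal to $\hat e$. Now pair the difference of the two connections with $\hat e$, and apply the residue theorem.

(3) The tangent space of $\calR^e$ at $o$ is $(T_o\calR)^e=H^1(X,\mathcal{Z}(-x_0))$, where $\mathcal{Z}$ is the flat bundle with fiber $\mathrm{Lie}\,Z_G(e)$ defined by $\rho$. It has dimension $g\dim Z_G(e)$. The moduli of framed $Z_G(e)$-bundles is smooth of the same dimension at the bundle defined by $\rho$, and near that point it maps injectively to $\calR^e$.
\end{proof}

\subsection{The degeneration}
Put $\tY=\calY\times_{\calR}\Def_o\calR$. Its fiber over $s=0$ is $\tY_0=T_o\calR\times\calP$. For $e\in\frg$, put
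\begin{equation*}
e_s=e^{\frh}+se^\perp.
\end{equation*}
The vector field of $e_s$ on $\calY\times\Gm$ extends to $\tY$. At a point $(x,p)\in\tY_0$, its value is
\begin{equation}\label{eq:vf}
(e^\perp\cdot o+e^{\frh}\cdot x,\ e^{\frh}\cdot p).
\end{equation}

\begin{cons}\label{cons:dR}
The functions $s^{-1}r_i$ are regular on $\Def_{\nabla_\rho}\calD$. Let $\calV$ classify a point of $\Def_{\nabla_\rho}\calD$, an element $\xi'\in\Xi$ and points $h_i\in E_{x_i}/L_i$, subject to
\begin{equation*}
s^{-1}r_i=s\Ad(h_i)\xi_i'\qquad(1\leq i\leq k).
\end{equation*}
This is a torsor over $\tY\times\Xi$ under the vector bundle $sT^*\calR+s^2T^*\calY$, which is $s^2$ times the relative cotangent bundle of $\tY\to\AA^1$. Define
\begin{equation*}
\sigma=-s^{-2}r_0^{\frh}-s^{-1}r_0^\perp,\qquad\text{so that}\qquad\langle\sigma,e\rangle=-s^{-2}\langle r_0,e_s\rangle.
\end{equation*}
We will see in Lem. \ref{l:mono} that $\sigma$ is regular on $\calV$. It is affine linear on the fibers over $\tY\times\Xi$. Up to a nonzero constant, the linear part of $\langle\sigma,e\rangle$ is the pairing with the vector field of $e_s$. This holds for $s\neq0$ by the description of the moment map, and hence everywhere.
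\end{cons}

We use subscripts $(s,\xi')$ for fibers over $\AA^1\times\Xi$.

\begin{lemma}\label{l:mono}
The map $\sigma$ is regular on $\calV$. Taking monodromy identifies $\calV_{0,\xi}$ with $\frg^{2g}\times\prod_iG/L_i$, and the zero locus of $\sigma$ in it with $A_\rho(\xi)$. The map $\sigma$ is a submersion on $\calV_{0,\xi}$ along this locus.
\end{lemma}
\begin{proof}
We use the Riemann--Hilbert correspondence for connections whose residues have small eigenvalues \cite{DeRH}. Near $x_i$, such a connection is brought to the form $d+\mathrm{const}\cdot dz/z$ by a unique gauge transformation equal to $1$ at $x_i$. This transformation depends holomorphically on the connection. Using tangential base points, we obtain monodromies $A_j,B_j\in G$, and we transport the $h_i$ to points of $G/L_i$. These data are holomorphic and $H$-equivariant near $s=0$, and they satisfy
\begin{equation*}
m:=\prod_j[A_j,B_j]\prod_ih_i\exp(s^2\xi_i')h_i^{-1}=\exp(-r_0).
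\end{equation*}

At $s=0$ we have $(A_j,B_j)=\rho$, so the monodromy lifts to a map to $\Def_\rho G^{2g}$. Over $s=0$ this lift is the differential at $\nabla_\rho$ of the monodromy map for framed connections with a pole at $x_0$ only. By the Riemann--Hilbert correspondence, it is a linear isomorphism.

Finally, $r_0=O(s)$ and $\kappa(m)=-r_0+O(r_0^2)$. As in Construction \ref{cons:betti}, we have $\kappa(m)^{\frh}=O(s^2)$, so $\sigma$ is regular. On $\calV_{0,\xi}$, the $\frh^\perp$-components of $\sigma$ and $\sigma_B$ are equal. Their $\frh$-components differ by a quadratic form in this common component. So the remaining claims follow from those for $\sigma_B$.
\end{proof}

When we apply Construction \ref{cons:Phi} to the whole family, we first remove from $\calV$ the closed subset of $\sigma^{-1}(0)$ where $\sigma$ is not a submersion relative to $\AA^1\times\Xi$. This does not change $\calV_{0,\xi}$. Let $\calA\to\AA^1\times\Xi$ be the remaining zero locus. It is a smooth family with $\calA_{0,\xi}=A_\rho(\xi)$.

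For $s\neq0$, the fiber $\calA_{s,\xi'}$ is a $G$-stable Zariski open subset of the moduli space of framed connections that are regular at $x_0$ and have $r_i$ conjugate to $s^2\xi_i'$. It does not depend on $\rho$.

\begin{prop}\label{p:lift}
Let $s\neq0$ be small and let $y\in PH_G^d(\calA_{s,\xi(s)})$.
\begin{enumerate}
\item The class $y$ is the pull-back, under the monodromy map, of a class $x\in H^d(M(t(s)))$.
\item Suppose that $y$, as an $H$-equivariant class, is the restriction of a class $\widetilde{y}\in H_H^d(\calA)$. Then $\nu_\rho(x)$ is the restriction of $\widetilde{y}$ to $A_\rho(\xi)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Consider all framed connections with the given classes of residues, on bundles that need not be semistable. They form an algebraic space locally of finite type. The Riemann--Hilbert correspondence identifies its analytification with $R(t(s))$; in particular it is smooth. Exhaust it by an increasing sequence of $G$-stable open subspaces of finite type, starting with $\calA_{s,\xi(s)}$. By \eqref{eq:rex}, we can extend $y$ successively to a pure class on each of them. Such a compatible system comes from a class on the union.

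(2) Pull $\calA$ back along $s\mapsto(s,\xi(s))$. By Lem. \ref{l:mono}, the monodromy gives a holomorphic $H$-equivariant map from this family to $\calB$ near $s=0$, which is an isomorphism on the special fibers. Hence we may compute $\nu_\rho(x)$ by pushing compact subsets of $A_\rho(\xi)$ into $\calA_{s,\xi(s)}$ inside $\calA$. The claim follows by homotopy invariance.
\end{proof}

The class $x$ in Prop. \ref{p:lift} need not be pure, since the monodromy map is not algebraic. This will be repaired by Lem. \ref{l:strict}.

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem A}\label{ss:pfA}
We take $\rho=1$, so that $H=G$ and $e_s=e$. The projection $\calV_{0,\xi}\to\tY_0$ is induced by $H^1(X,\CC)\to H^1(X,\calO_X)$, whose kernel is Lagrangian. So the special fiber is in the situation of Sec. \ref{ss:gen}.

Let $\widetilde{\calN}\subset\tY\times\PP$ be the locus of $(y,[e])$ such that $e$ is nilpotent and fixes $y$. Its fiber over $s=0$ is $\calN$.

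We claim that $\widetilde{\calN}$ is null. Over $s=0$ this follows from \eqref{eq:a}. Over $s\neq0$, pairing with $r_i$ is a character of the $i$-th parabolic subalgebra for $i\geq1$, so it kills the nilpotent element $\hat e(x_i)$. Then $\langle r_0,e\rangle=0$ by Lem. \ref{l:nilp}(2).

\begin{lemma}\label{l:gysin}
The Gysin map $s^!:WH^G(\widetilde{\calN})\to WH^G(\calN)$ is surjective.
\end{lemma}
\begin{proof}
We stratify $\widetilde{\calN}$ by the orbit of $e$. Let $K$ be the stabilizer of the line $[e]$. The stratum of $e$ is $G\times^K\tY^e$. By Lem. \ref{l:strata}, it suffices to show that
\begin{equation*}
s^!:WH^{K^\circ}(\tY^e)\to WH^{K^\circ}((T_o\calR)^e\times\calP^e)
\end{equation*}
is surjective. By \eqref{eq:rex}, we may replace $\tY^e$ by any $K^\circ$-stable open subset containing the special fiber.

Let $U$ be the connected component of $o$ in the smooth locus of $\calR^e$. By Lem. \ref{l:nilp}(3), $\Def_oU$ is an open subset of $(\Def_o\calR)^e$ that contains the special fiber. Let $Z$ be its preimage in $\tY^e$.

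By Lem. \ref{l:nilp}(1), the section $\hat e$ reduces the universal bundle on $U\times X$ to $K$. The associated $K/K^\circ$-cover of $X$ is trivial at $o$, hence at every point of $U$. Using the trivialization at $x_0$, we get a canonical reduction to $K^\circ$. Its restrictions to $x_1,\dots,x_k$ are $K^\circ$-equivariant $K^\circ$-torsors on $U$. The variety $Z$ is the associated bundle over $\Def_oU$, with fiber $\calP^e=\prod_i(G/P_i)^e$. We therefore have a smooth morphism of stacks
\begin{equation*}
[Z/K^\circ]\to[\calP^e/(K^\circ)^k]\times\AA^1.
\end{equation*}
Pull back a class from $[\calP^e/(K^\circ)^k]$, and then apply $s^!$. Up to the vector space factor $(T_o\calR)^e$, the result is its restriction to the diagonal subgroup:
\begin{equation}\label{eq:diag}
H_*^{BM,(K^\circ)^k}(\calP^e)\to H_*^{BM,K^\circ}(\calP^e).
\end{equation}

The homology of a Springer fiber is spanned by algebraic cycles \cite{DLP}, and it surjects onto the homology of $(G/P_i)^e$ \cite{BM}. Hence $H_*(\calP^e)$ is even and pure. Both sides of \eqref{eq:diag} are then pure and free over the cohomology rings of the classifying spaces, and any lift of a basis of $H_*(\calP^e)$ is a basis. So \eqref{eq:diag} is surjective.
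\end{proof}

We can now finish the proof. Every class in $H^*(Q(\xi))$ is the restriction of a class in $PH_G^*(\calA)$. By Prop. \ref{p:gen}, there are two kinds of classes to check.
\begin{itemize}
\item The subring $\Taut$ is the image of $H_G^*(\calP)$. This ring is generated by the characteristic classes of the tautological $L_i$-bundles, which are defined on all of $\tY$.
\item Let $z\in WH^G(\calN)$. By Lem. \ref{l:gysin} we can write $z=s^!\widetilde{z}$, and then $\Phi(z)$ is the restriction of $\Phi(\widetilde{z})$.
\end{itemize}
By Prop. \ref{p:lift}, the map $\nu$ is surjective on $H^*(M(t(s)))$. By Prop. \ref{p:pure} and Lem. \ref{l:strict}, it is surjective on $PH^*(M(t(s)))$.

The numbers $\dim PH^d(M(t))$ are constant on a dense Zariski open subset of $\mathbf{Z}$. An arc in the direction $\xi$ whose cubic term is general meets this subset. This gives \eqref{eq:ineq}, and completes the proof of Th. A. \qed

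\subsection{Proof of Theorem B}\label{ss:pfB}
Choose a very generic $\xi$, and an arc in this direction that meets the open subset just mentioned.

\subsubsection{The cycles}
Let $S_{\calO}\subset\calY\times\PP$ be the locus of $(y,[e'])$ such that $e'\in\calO$ fixes $y$. By Lem. \ref{l:nilp}(1), each of its points determines a $Z_G(e)$-bundle on $X$, and hence a $\Gamma_e$-cover of $X$. This defines a locally constant function
\begin{equation*}
\mathrm{cov}:S_{\calO}\to\Hom(\pi,\Gamma_e)/\Gamma_e.
\end{equation*}

Let $\gamma$ be one of the classes counted by $n_g(e)$. Choose a lift $\rho_\gamma:\pi\to Z_G(e)$ with finite image, and let $o_\gamma\in\calR^e$ be the corresponding point. Choose a point $p$ on a component of $\calP^e$ of maximal dimension.

By Lem. \ref{l:nilp}, $\calR^e$ is smooth at $o_\gamma$, and near this point $\calY^e\to\calR^e$ is an \'etale locally trivial fibration with fiber $\calP^e$. So $S_{\calO}$ has an irreducible component through $(o_\gamma,p,[e])$ of dimension
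\begin{equation*}
d_e=\dim G-1+(g-1)\dim Z_G(e)+\dim\calP^e.
\end{equation*}
Let $S_\gamma$ be its closure in $\calY\times\PP$. We have $\mathrm{cov}=\gamma$ on $S_\gamma\cap S_{\calO}$.

As in Sec. \ref{ss:pfA}, Lem. \ref{l:nilp}(2) shows that $S_\gamma$ is null for the map $r_0$ on $\calV_{s,\xi(s)}$, for $s\neq0$. Its codimension in $\calY\times\PP$ is $r+\dim G$. We thus get a class
\begin{equation*}
y_\gamma=\Phi([S_\gamma])\in PH_G^{2r}(\calA_{s,\xi(s)}).
\end{equation*}
By Prop. \ref{p:lift}(1), it extends to a class $x_\gamma\in H^{2r}(M(t(s)))$.

\subsubsection{Their specializations}
Fix one class $\gamma_0$, and perform Construction \ref{cons:dR} for $\rho=\rho_{\gamma_0}$. Let $\widetilde{S}_\gamma\subset\tY\times\PP$ be the closure of
\begin{equation*}
\{(y,s,[e'])\mid s\neq0,\ (y,[e'_s])\in S_\gamma\}.
\end{equation*}
It is null for $\sigma$ by continuity, and $\Phi([\widetilde{S}_\gamma])$ restricts to $y_\gamma$. By Prop. \ref{p:lift}(2),
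\begin{equation}\label{eq:nux}
\nu_\rho(x_\gamma)=\Phi(z_\gamma),\qquad\text{where }z_\gamma=s^![\widetilde{S}_\gamma].
\end{equation}
In particular $\nu_\rho(x_\gamma)$ is pure. Here $z_\gamma$ is an effective cycle of dimension $d_e$, whose support is the special fiber of $\widetilde{S}_\gamma$. It lies in $I_0\subset I$, where these loci are formed for $\calV_{0,\xi}\to\tY_0$.

Consider the point $b=(0,p,[e])\in T_o\calR\times\calP\times\PP$. It lies on $\widetilde{S}_{\gamma_0}$, being the limit of the points $(o,p,s,[e])$. On the other hand, the map $(y,s,[e'])\mapsto(y,[e'_s])$ is regular near $b$. It sends $b$ to the point $(o,p,[e])\in S_{\calO}$, where $\mathrm{cov}=\gamma_0$. Hence $b\notin\widetilde{S}_\gamma$ for $\gamma\neq\gamma_0$.

\begin{lemma}\label{l:dim}
The dimension of $I$ at $b$ is at most $d_e$.
\end{lemma}
\begin{proof}
Let $E$ be the bundle defined by $\rho$. We have an exact sequence
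\begin{equation*}
0\to\frh^\perp\to T_o\calR\to V\to0,\qquad V=H^1(X,\ad E).
\end{equation*}
By \eqref{eq:vf}, a point of $I$ is determined by a line $[e']$ in $\frh$, a point of $\calP^{e'}$, and an element of $T_o\calR$ whose image lies in $V^{e'}$. Since $\rho$ has finite image, $V^{e'}$ is the first coherent cohomology of the flat bundle with fiber $\mathrm{Lie}\,Z_G(e')$. By Riemann--Roch,
\begin{equation*}
\dim V^{e'}=(g-1)\dim Z_G(e')+\dim Z_H(e').
\end{equation*}

Consider a family of $H$-orbits in $\frh-\{0\}$ that is stable under scaling and depends on $l$ parameters, and on which $\dim Z_H(e')$, $\dim Z_G(e')$ and $\dim\calP^{e'}$ are constant. The part of $I$ lying over it has dimension
\begin{equation*}
\dim G-1+l+(g-1)\dim Z_G(e')+\dim\calP^{e'}.
\end{equation*}
We always have $l\leq\rk G$. For $e'$ near $e$, we have $\dim\calP^{e'}\leq\dim\calP^e$.

The set $\calO\cap\frh$ consists of finitely many $H$-orbits. For them $l=0$, and the above dimension is $d_e$. If $e'\notin\calO$ is near $e$, then $\dim Z_G(e')\leq\dim Z_G(e)-2$ because $e$ is rigid. In this case the dimension is at most $d_e+\rk G-(2g-2)<d_e$.
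\end{proof}

\subsubsection{End of the proof}
Suppose that $\sum_\gamma c_\gamma x_\gamma$ is killed by $\nu_\rho$, where $\rho=\rho_{\gamma_0}$. By \eqref{eq:nux} and Lem. \ref{l:cayley}(3),
\begin{equation*}
\sum_\gamma c_\gamma z_\gamma\in a^!H^{BM,H}_{2d_e+2}(I).
\end{equation*}
By Lem. \ref{l:dim}, there is an $H$-stable open neighborhood $I'\subset I$ of $b$ that has dimension $d_e$ and misses $\widetilde{S}_\gamma$ for all $\gamma\neq\gamma_0$. The group $H^{BM,H}_{2d_e+2}(I')$ vanishes, so $c_{\gamma_0}z_{\gamma_0}$ restricts to zero on $I'\cap I_0$. But $z_{\gamma_0}$ restricts there to a nonzero effective cycle of top dimension. Hence $c_{\gamma_0}=0$.

This holds for every $\gamma_0$. So the images of the classes $x_\gamma$ under $\bigoplus_{\gamma_0}\nu_{\rho_{\gamma_0}}$ are linearly independent, and they are pure. By Lem. \ref{l:strict}, they are also images of pure classes. This proves that $\dim PH^{2r}(M(t(s)))\geq n_g(e)$.

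Finally, by \cite[Lemme 5.11]{BS} there is a finite subgroup $F\subset Z_G(e)$ that surjects onto $\Gamma_e$. The Frobenius formula gives $|\Hom(\pi,F)|\geq|F|^{2g-1}$. The fibers of $\Hom(\pi,F)\to\Hom(\pi,\Gamma_e)$ have at most $(|F|/|\Gamma_e|)^{2g}$ elements. Therefore $n_g(e)\geq|\Gamma_e|^{2g-1}/|F|$, and the proof of Th. B is complete. \qed

\end{document}
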